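\documentclass[letterpaper,reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\tubes}{\mathbb{T}}
\newcommand{\Nik}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Pf}{\operatorname{Pf}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Sharp Kakeya estimates for tubes whose directions lie on a manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the Nikodym maximal function formed from $\delta$-tubes whose directions lie on a smooth $k$-dimensional manifold is bounded on $L^{k+1}(\RR^n)$, up to a factor $\delta^{-\eps}$. The exponent is sharp and does not depend on $n$. The case $k=n-1$ is the Kakeya maximal conjecture, recently established by OpenAI. For algebraic sets of directions we prove more: once the length of the tube is averaged logarithmically, there is no loss in $\delta$ at all. This gives a maximal ergodic theorem for arbitrarily many directions. The proof is self-contained, and uses an obstacle problem for the quaternionic Monge--Amp\`ere operator.
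\end{abstract}

\section{Introduction}

A $\delta$-tube in $\RR^n$ is the set of points within distance $\delta$ of a segment of length one. For a set of directions $\Omega\subset S^{n-1}$, define the Nikodym maximal function
$$
\Nik_{\Omega,\delta}f(x)=\sup_T\frac1{|T|}\int_T|f|,
$$
where $T$ ranges over the $\delta$-tubes that contain $x$ and point in a direction from $\Omega$. Our first result determines its norm when $\Omega$ is a manifold.

\begin{thm}\label{manifoldThm}
Let $\Omega\subset S^{n-1}$ be a compact $C^\infty$ submanifold of dimension $k$. For each $1\le p\le\infty$ and $\eps>0$ there is a constant $C$ so that for all $0<\delta\le1/2$,
\begin{equation}\label{manifoldBound}
\|\Nik_{\Omega,\delta}f\|_p\le C\delta^{-\eps}\max\big(1,\delta^{1-(k+1)/p}\big)\|f\|_p .
\end{equation}
\end{thm}

Thus the critical exponent is $k+1$, however large $n$ is and however $\Omega$ curves. For the rank-one directions in the space of $j\times j$ matrices, for instance, it is $2j-1$, while the ambient dimension is $j^2$.

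Here is the same estimate in terms of shadings. Let $\tubes$ be any set of $\delta$-tubes with directions in $\Omega$, and let $Y(T)\subset T$ satisfy $|Y(T)|\ge\lambda|T|$. Applying \eqref{manifoldBound} to the indicator function of $\bigcup Y(T)$ gives
\begin{equation}\label{volumeBound}
\Big|\bigcup_{T\in\tubes}Y(T)\Big|\ge c_\eps\delta^{\eps}\lambda^{k+1}\Big|\bigcup_{T\in\tubes}T\Big| .
\end{equation}
No spacing condition on the tubes is needed. There is a corresponding statement about Hausdorff dimension.

\begin{cor}\label{dimCor}
Let $\Omega$ be as in Theorem \ref{manifoldThm}, let $0<\alpha\le1$, and let $E,E'\subset\RR^n$. Suppose each point of $E'$ lies on a line with direction in $\Omega$ that meets $E$ in a set of dimension at least $\alpha$. Then $\dim E\ge\dim E'-(k+1)(1-\alpha)$.
\end{cor}

Behind Theorem \ref{manifoldThm} is an inequality with no $\eps$ in it. Write $N_\delta(E)$ for the $\delta$-neighborhood of $E$, and $f_\delta(x)$ for the average of $|f|$ over $B(x,\delta)$.

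\begin{thm}\label{mainThm}
Let $\Omega\subset S^{n-1}$ be a semi-algebraic set of dimension $k$. There is a constant $C=C(\Omega)$ so that for every Borel set $E\subset\RR^n$, every $0<\delta\le1/2$, and every $\lambda>0$,
\begin{equation}\label{weakType}
\Big|\Big\{x\colon\sup_{e\in\Omega}\frac1{\log(1/\delta)}\int_{-1}^1\chi_E(x+te)\frac{dt}{\delta+|t|}>\lambda\Big\}\Big|\le C\lambda^{-(k+1)}|N_\delta(E)| .
\end{equation}
For each $p>k+1$ there is a constant $C_p$, independent of $\delta$, so that
\begin{equation}\label{strongType}
\Big\|\sup_{e\in\Omega}\frac1{\log(1/\delta)}\int_{-1}^1f_\delta(x+te)\frac{dt}{\delta+|t|}\Big\|_p\le C_p\|f\|_p .
\end{equation}
\end{thm}

The kernel in \eqref{strongType} has total mass comparable to one. It gives equal weight to each dyadic length between $\delta$ and $1$. Because the constant is uniform, we can pass to lines that are infinitely long and infinitely thin.

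\begin{thm}\label{ergodicThm}
Let $\Omega$ be as in Theorem \ref{mainThm} and let $k+1<p<\infty$. Suppose $\RR^n$ acts measurably on a standard probability space, preserving the measure. Let $\mathbb E_e$ be the conditional expectation onto the sets invariant under $\RR e$. Then for every countable set $\Omega'\subset\Omega$,
$$
\Big\|\sup_{e\in\Omega'}|\mathbb E_ef|\Big\|_p\le C_p\|f\|_p ,
$$
where $C_p$ depends only on $p$ and $\Omega$.
\end{thm}

\subsection{Previous work}

For $\Omega=S^{n-1}$, estimate \eqref{manifoldBound} is equivalent to the Kakeya maximal conjecture \cite{Tao}. Wolff \cite{Wolff} proved it for $p\le(n+2)/2$. Katz and Zahl \cite{KZ} broke the barrier $5/2$ for the Hausdorff dimension of Besicovitch sets in $\RR^3$, and Wang and Zahl \cite{WZ} reached dimension $3$. In 2026, OpenAI \cite{OAI1} proved the maximal conjecture in $\RR^3$ and the Hausdorff dimension conjecture in $\RR^4$. They then announced a proof of the local smoothing conjecture in every dimension \cite{OAI2}, which implies the case $k=n-1$ of Theorem \ref{manifoldThm}. That case is therefore not new. The same applies to the case in which $\Omega$ lies in a great $k$-sphere, which follows by Fubini's theorem. We also make no claim of novelty for round cones, which are closely tied to local smoothing.

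For general $\Omega$, the following ranges were available.
\begin{itemize}
\item \textbf{Curves.} When $k=1$ the critical exponent is $2$, and Fourier methods apply. Results of this kind go back to C\'ordoba \cite{Cordoba}.
\item \textbf{Small $p$.} Di Plinio and Parissis \cite{DP} proved the sharp $L^2$ bound for algebraic $\Omega$ of any dimension. See \cite{DP2} for a survey with open problems.
\item \textbf{Large $p$.} For $p\ge n$ one can enlarge $\Omega$ to the whole sphere.
\end{itemize}
To our knowledge, the critical estimate for a general manifold with $2\le k\le n-2$ is new, and Theorem \ref{mainThm} is new even for the whole sphere when $n\ge3$. The latter theorem is a Euclidean counterpart of the loss-free finite field inequality of Ellenberg, Oberlin, and Tao \cite{EOT}. For the standard torus and the set of all rational directions, Theorem \ref{ergodicThm} can also be obtained from their inequality.

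The idea of using the quaternionic Hessian, its determinant, and an auxiliary complex variable in this subject comes from \cite{OAI2}. Our knowledge of that manuscript is second-hand \cite{Temur,Wang}. We use no result from it, and claim no priority for the general method. The quaternionic Monge--Amp\`ere operator was introduced by Alesker \cite{Alesker}, and the operators $d_0,d_1$ below are as in Wan and Wang \cite{WW}. The arguments in Section \ref{detSection} adapt those of Bedford and Taylor \cite{BT1,BT2}. The additional ingredients here are a logarithmic pole along the complexified variety of directions, and an obstacle whose depth matches the number of dyadic lengths.

\subsection{Three enemies}

\subsubsection{The ball}
Let $f=\chi_{B(0,\delta)}$. Then $\Nik_{\Omega,\delta}f\gtrsim\delta$ on the $\delta$-neighborhood of the cone $\{te\colon e\in\Omega,\ |t|\le1/2\}$, a set of volume about $\delta^{n-k-1}$. Hence \eqref{manifoldBound} is sharp apart from the factor $\delta^{-\eps}$. The same example shows that the exponent $k+1$ in \eqref{weakType} cannot be lowered.

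\subsubsection{The Besicovitch construction}
Already in the plane, Besicovitch's construction shows that $\Nik_{S^1,\delta}$ is not uniformly bounded on any $L^p$ with $p<\infty$. So some averaging over lengths is necessary in Theorem \ref{mainThm}. Informally, the theorem says that tubes cannot be compressed at a positive proportion of all lengths simultaneously.

\subsubsection{The quadric}
In $\RR^3$, the Wolff axioms force $|\bigcup T|\gtrsim_\eps\delta^\eps\sum|T|$ \cite{WZ}. In higher dimensions, tubes near a quadric show that they do not, and Guth and Zahl \cite{GZ} conjectured that the polynomial Wolff axioms are the right replacement. Inequality \eqref{volumeBound} controls the dependence on the shading, but it gives no lower bound for $|\bigcup T|$ under those axioms. We do not prove their conjecture. Nor do we prove the conjectured analogue of Theorem \ref{ergodicThm} for infinitely thin segments of finite length \cite{DP}.

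\subsection{A sketch of the proof}
Over a finite field, the method of multiplicities \cite{Dvir,DKSS} begins with a polynomial $\Pi$ that vanishes to high order on $E$. If a line meets $E$ often, then $\Pi$ vanishes to fairly high order along the entire line, and there cannot be many points where this happens.

We replace $\log|\Pi(x+\eta)|$ by a function $u(x,\eta)$, where $x\in\RR^n$ and $\eta\in\CC^n$. It has a logarithmic well at $\eta=0$ above each point of $E$. A real line, together with the complex multiples of its direction, forms a copy of $\RR^3$ on which $u$ is subharmonic. The Newtonian kernel of $\RR^3$ is the source of the weight $1/|t|$ in Theorem \ref{mainThm}. If a line through $x$ is rich, then $u(x,\cdot)$ is very negative near its direction, and complex analysis spreads this over a fixed portion of the variety. Each such $x$ then uses up Monge--Amp\`ere mass $\lambda^{k+1}$. The total mass available is proportional to the volume of $E$.

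\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. Inequalities between Hermitian matrices are in the sense of quadratic forms, and $|\cdot|$ applied to a set denotes Lebesgue outer measure. We abbreviate ``plurisubharmonic'' to ``psh''; it always has its usual complex meaning.

\section{The quaternionic determinant}\label{detSection}

\subsection{Linear algebra}
Fix $\Lambda>0$ and let $X=(\RR^n/\Lambda\ZZ^n)\times\CC^n$, with coordinates $(x,\eta)$. Put
$$
D_i=\partial/\partial x_i,\qquad \partial_i=2\,\partial/\partial\eta_i,\qquad \bar\partial_i=2\,\partial/\partial\bar\eta_i .
$$
For a real function $u$ on $X$, define
$$
A(u)_{ij}=(D_iD_j+\partial_i\bar\partial_j)u,\qquad B(u)_{ij}=(D_i\partial_j-D_j\partial_i)u,\qquad
Q(u)=\begin{pmatrix}A&B\\-\bar B&\bar A\end{pmatrix}.
$$
The $2n\times2n$ matrix $Q(u)$ is Hermitian and has trace $2\Delta u$. It depends linearly on the real Hessian $M=\nabla^2u$, and we write $Q[M]$ when we wish to emphasize this. Consider the columns of operators
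$$
\alpha=(D_1,\ldots,D_n,\bar\partial_1,\ldots,\bar\partial_n),\qquad
\beta=(\partial_1,\ldots,\partial_n,-D_1,\ldots,-D_n),
$$
and let $J=\left(\begin{smallmatrix}0&-\Id\\ \Id&0\end{smallmatrix}\right)$. Comparing the four blocks, we find that for real $f$ and $u$,
\begin{align}
Q[\nabla f\otimes\nabla f]&=(\alpha f)(\alpha f)^*+(\beta f)(\beta f)^*,\label{rankOne}\\
(Q(u)J)_{\mu\nu}&=(\alpha_\mu\beta_\nu-\alpha_\nu\beta_\mu)u.\label{skew}
\end{align}
By \eqref{rankOne}, $M\ge0$ implies $Q[M]\ge0$. By \eqref{skew}, $Q[M]J$ is antisymmetric. We may therefore define the polynomial
$$
F[M]=\Pf(Q[M]J)/\Pf(J),\qquad F(u)=F[\nabla^2u].
$$
Let $F'[M](M')$ be the derivative of $F$ at $M$ in the direction $M'$.

\begin{lem}\label{algebraLem}
Suppose $Q[M]\ge0$. Then $F[M]=\sqrt{\det Q[M]}\le\det A[M]$, with equality if $B[M]=0$. Furthermore, $F'[M](M')\ge0$ whenever $M'\ge0$.
\end{lem}
\begin{proof}
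We have $F^2=\det Q$. On the segment from $M$ to $\frac13\Id$, the matrix $Q$ is positive definite except possibly at $M$. At the other endpoint, $Q=\Id$ and $F=1$. Hence $F[M]$ is the nonnegative square root. Fischer's inequality for block matrices gives $\det Q\le\det A\det\bar A=(\det A)^2$. Finally, $\det Q[M+tM']$ is nondecreasing for $t\ge0$.
\end{proof}

\begin{defn}
A continuous real function $u$ is \emph{admissible} if $Q(u)\ge0$ in the sense of distributions.
\end{defn}

If $H$ is a positive definite Hermitian matrix, then by \eqref{rankOne} the operator $u\mapsto\operatorname{tr}(HQ(u))$ becomes the Laplacian after a linear change of variables. A function is admissible exactly when it is subharmonic for each of these operators. Thus admissibility is a local property, and it is preserved by translations, averages, and maxima. The supremum of a family of admissible functions is admissible provided it is continuous. A continuous psh function of $\eta$ alone is admissible, and it has $B=0$.

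\subsection{The comparison principle}

\begin{lem}\label{comparisonLem}
Let $u,w\in C^{1,1}_{\mathrm{loc}}(X)$ be admissible, and suppose that $\{u<w\}$ has compact closure. Then
$$
\int_{\{u<w\}}F(w)\le\int_{\{u<w\}}F(u).
$$
\end{lem}
\begin{proof}
Let $e_1,\ldots,e_{2n}$ generate an exterior algebra. On functions with values in this algebra, define $d_0=\sum e_\mu\wedge\alpha_\mu$ and $d_1=\sum e_\mu\wedge\beta_\mu$. Then $d_0$ obeys the graded Leibniz rule, and $d_0^2=0$. By \eqref{skew},
$$
(d_0d_1v)^n=n!\,\Pf(J)\,F(v)\,e_1\wedge\cdots\wedge e_{2n}.
$$
Let $v$ and $f$ be smooth, and put $\omega=d_0d_1v$. Since $d_0\omega=0$, we have $d_0d_1f\wedge\omega^{n-1}=d_0(d_1f\wedge\omega^{n-1})$. Also, $d_0f\wedge d_1f$ is obtained from $d_0d_1f$ by replacing $\nabla^2f$ with $\nabla f\otimes\nabla f$. If $\kappa$ is smooth and $\kappa(f)$ has compact support, integration by parts therefore gives
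\begin{equation}\label{parts}
\int\kappa(f)\,F'[\nabla^2v](\nabla^2f)=-\int\kappa'(f)\,F'[\nabla^2v](\nabla f\otimes\nabla f).
\end{equation}

Now take $f=w-u$ and $v=u+tf$ with $0\le t\le1$. Let $\kappa$ be nondecreasing, and zero on a neighborhood of $(-\infty,0]$. Identity \eqref{parts} remains valid. To see this, mollify $f$ and $v$ on a compact neighborhood of the closure of $\{f>0\}$; the second derivatives converge boundedly almost everywhere. By Lemma \ref{algebraLem}, the right side of \eqref{parts} is nonpositive. Integrating in $t$, we obtain $\int\kappa(f)(F(w)-F(u))\le0$. It remains to let $\kappa$ increase to $\chi_{(0,\infty)}$.
\end{proof}

\begin{cor}[Total mass]\label{massCor}
Let $\Psi$ be a smooth psh function on $\CC^n$ such that $\Psi-C_0\log(1+|\eta|^2)$ is bounded above, where $C_0\ge0$. Then $\int_{\CC^n}\det A(\Psi)\le C(n)(C_0+1)^n$.
\end{cor}
\begin{proof}
Apply Lemma \ref{comparisonLem} with $w=\Psi$ and $u=(C_0+1)\log(1+|\eta|^2)-j$, and let $j\to\infty$. Here $F(u)=4^n(C_0+1)^n(1+|\eta|^2)^{-n-1}$, which is integrable.
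\end{proof}

\subsection{Envelopes}

\begin{lem}\label{envelopeLem}
Let $h\in C^\infty(X)$ have bounded second derivatives, and suppose that some admissible function lies below $h$. Let $u$ be the supremum of all such functions. Then $u$ is admissible, $u\in C^{1,1}_{\mathrm{loc}}$, and the following hold.
\begin{itemize}
\item[(a)] If $\nabla_x^2h\le C_0\Id$ everywhere, then $\nabla_x^2u\le C_0\Id$ almost everywhere.
\item[(b)] $F(u)=0$ almost everywhere on $\{u<h\}$.
\item[(c)] $0\le A(u)\le A(h)$ almost everywhere on $\{u=h\}$.
\end{itemize}
\end{lem}
\begin{proof}
Call an admissible function below $h$ a competitor. Let $v\in\RR^n\times\CC^n$, and put $C_v=\sup_X\nabla^2h[v,v]$. If $u_1$ and $u_2$ are competitors, then so is $\frac12\big(u_1(\cdot+v)+u_2(\cdot-v)-C_v\big)$. Hence
$$
u(\cdot+v)+u(\cdot-v)-2u\le C_v .
$$
Since $u$ is locally bounded, it is locally the sum of a concave function and a quadratic. In particular it is continuous, and thus admissible. Its distributional Hessian is bounded above and has nonnegative trace, so the Hessian is bounded. This proves that $u\in C^{1,1}_{\mathrm{loc}}$. Taking $v\in\RR^n\times\{0\}$ proves (a).

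At almost every point $p_0$, the function $u$ has a second-order Taylor polynomial $u_0$, and $Q(u_0)\ge0$. If $u(p_0)=h(p_0)$, then $h-u$ has a minimum at $p_0$, which gives (c). Suppose instead that $u(p_0)<h(p_0)$ and $Q(u_0)>0$. For small $\nu>0$, the polynomial
$$
u_1(p)=u_0(p)-\nu|p-p_0|^2+\nu t^2/2
$$
is admissible. If $t>0$ is small enough, then $u_1<h$ on $B(p_0,t)$ and $u_1<u$ near the boundary of this ball. Replacing $u$ by $\max(u,u_1)$ inside the ball produces a competitor that exceeds $u$ at $p_0$. This is impossible, so $\det Q(u_0)=0$, and (b) follows.
\end{proof}

\section{Building the potential}

\subsection{A normal form for the directions}
Fix $0\le k\le n-1$, put $m=n-1-k$, and let $D\ge1$ be an integer.

\begin{defn}\label{normalDefn}
A set $V\subset\RR^n$ is in \emph{normal form}, with complexity $D$, if
$$
V=\{a=(1,z,y)\in\RR\times\RR^k\times\RR^m\colon |a|\le D,\ G(z,y)=0\},
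$$
where $G=(G_1,\ldots,G_m)$ has the following properties.
\begin{itemize}
\item $G_j$ is a polynomial in $z$ and the single variable $y_j$, and it is monic of positive degree in $y_j$.
\item The total degree of $G_j$ and the magnitudes of its coefficients are at most $D$.
\end{itemize}
\end{defn}

When $k=n-1$ there are no equations. All of our results follow from the next proposition, in which $\delta$ has been rescaled to $1$.

\begin{prop}\label{mainProp}
Let $V$ be in normal form with complexity $D$. Let $E\subset\RR^n$ be a Borel set, let $L\ge2$, and let $\lambda>0$. Define
$$
E^*=\Big\{x\colon\int_{-L}^L\chi_E(x+ta)\frac{dt}{1+|t|}>\lambda\log L\ \text{ for some }a\in V\Big\}.
$$
Then $|E^*|\le C(n,D)\lambda^{-(k+1)}|N_1(E)|$.
\end{prop}

The proof occupies this section and the next. Throughout it, implicit constants depend only on $n$ and $D$.

\subsection{Choosing the scales}
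We may assume that $|N_1(E)|<\infty$, so that $E$ is bounded. We may also assume $\lambda\le4$, since otherwise $E^*$ is empty. Trivially, $|E^*|\le|N_{2DL}(E)|\lesssim L^n|N_1(E)|$. This settles the cases in which $\lambda\le L^{-n}$ or $L\lesssim1$. We therefore assume that $\lambda>L^{-n}$ and that $L$ is large. Our parameters are listed below.
\begin{center}
\begin{tabular}{l|l}
Parameter & Role\\ \hline
$d=c_1\lambda$ & Multiplicity to be detected\\
$\gamma=L^{-n-2}$ & Permitted error in a direction\\
$s=\gamma^{2D}$ & Width of the pole along the variety\\
$K=\log(1/s)\sim\log L$ & Depth of the wells\\
$r=s^{D+1}$ & Radius of the wells\\
$r'=r^{1/d}$ & Radius of a discarded cylinder
\end{tabular}
\end{center}
Here $0<c_1<1/8$ is a small constant, which will be fixed in Section \ref{wellSection}. The implicit constants in the lemmas below do not depend on $c_1$. We choose $c_1$ first and then take $L$ large, so that $\gamma\le d$.

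Choose $\Lambda$ so large that $N_{2DL}(E)$ embeds in $\RR^n/\Lambda\ZZ^n$. Mollifying $\chi_{N_2(E)}$ gives a smooth function $W$ on this torus with
$$
0\le W\le1,\qquad W=1\text{ on }N_1(E),\qquad|\nabla^2W|\lesssim1,\qquad|\operatorname{supp}W|\lesssim|N_1(E)| .
$$

\subsection{The pole and the wells}
Write $\eta=(\tau,\zeta,\xi)\in\CC\times\CC^k\times\CC^m$. For $\tau\ne0$, put $b(\eta)=G(\zeta/\tau,\xi/\tau)$. Then $\tau^Db(\eta)$ is a homogeneous polynomial map of degree $D$. For a small parameter $\sigma>0$, define
\begin{align*}
\phi(\eta)&=\log\big(|\tau^Db(\eta)|^2+s^2|\tau|^{2D}+\sigma(1+|\eta|^2)^D\big),\\
w(\eta)&=\phi(\eta)+\tfrac d2\log\big(r^2+|\tau|^2+|\zeta|^2\big).
\end{align*}
Both functions are smooth and psh on $\CC^n$. The argument of the logarithm in $\phi$ is a real polynomial of degree $2D$ that is at least $\sigma(1+|\eta|^2)^D$, so $\phi$ has bounded second derivatives. Let $\phi_0$ and $w_0$ be the corresponding functions with $\sigma=0$. Thus
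\begin{equation}\label{phiZero}
\phi_0(\eta)=2D\log|\tau|+\log\big(s^2+|b(\eta)|^2\big).
\end{equation}
Define the compact set
$$
\cK=\{\eta\colon|\tau|\ge r',\ |\eta|\le1/s\}.
$$
As $\sigma\to0$, we have $\phi\to\phi_0$ in $C^2$ near $\cK$. Fix $\sigma$ small enough that
\begin{equation}\label{sigmaChoice}
\phi_0\le\phi\le\phi_0+d\ \text{ on }\cK,\qquad\int_{\cK}|\det A(w)-\det A(w_0)|\le\gamma d^{k+1}.
\end{equation}
None of our estimates will depend on $\sigma$.

Next, fix a smooth nondecreasing function $\theta$ with $\theta(t)=t+1$ for $t\le-2$ and $\theta(t)=0$ for $t\ge0$. Put $\rho=(r^2+|\eta|^2)^{1/2}$ and $\ell(\eta)=\theta(\log\rho)$. Then $\ell=0$ for $|\eta|\ge1$, and
\begin{equation}\label{wellBounds}
-(D+1)K\le\ell\le0,\qquad|\ell|\lesssim1/\rho,\qquad\ell\le-K\ \text{ for }|\eta|\le2Dr .
\end{equation}
Our obstacle is
$$
h(x,\eta)=\phi(\eta)+d\log(1+|\eta|^2)+W(x)\ell(\eta).
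$$
Replacing the last term by $-(D+1)K$ gives an admissible function below $h$. Let $u$ be the envelope of $h$ from Lemma \ref{envelopeLem}. Then
\begin{equation}\label{uBounds}
\phi+d\log(1+|\eta|^2)-(D+1)K\le u\le h,\qquad\nabla_x^2u\le C_1K\Id,
\end{equation}
where $C_1\lesssim1$.

\subsection{Wells are cheap}

\begin{lem}\label{costLem}
We have $\displaystyle\int_{\{u<w\}}\det A(w)\,dx\,d\eta\lesssim|N_1(E)|$.
\end{lem}
\begin{proof}
We have $w\le\phi+\frac d2\log(1+|\eta|^2)$. By \eqref{uBounds}, the set $\{u<w\}$ has compact closure. Moreover, $h<w$ is possible only where $W\ell\ne0$. Lemmas \ref{comparisonLem}, \ref{envelopeLem}(b), and \ref{algebraLem} give
\begin{equation}\label{contactBound}
\int_{\{u<w\}}\det A(w)\le\int_{\{u=h,\ x\in\operatorname{supp}W,\ |\eta|\le1\}}\det A(u).
\end{equation}

We now estimate $A(h)$ for $|\eta|\le1$. The function $\theta''(\log\rho)$ vanishes unless $\rho\sim1$, so $A(\ell)\lesssim A(\log\rho)+\Id$. By \eqref{wellBounds},
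$$
A(h)=A(\phi)+dA\big(\log(1+|\eta|^2)\big)+WA(\ell)+\ell\,\nabla^2W\lesssim A(\phi)+A(\log\rho)+\rho^{-1}\Id .
$$
To absorb the last term, let $R$ be the matrix with entries $(\partial_i\log\rho)(\bar\partial_j\log\rho)$. Both $R$ and $A(\log\rho)$ are nonnegative, and the chain rule gives $4\Id=A(\rho^2)=2\rho^2A(\log\rho)+4\rho^2R$. Hence for $\rho\le2$,
$$
A\big(\log(1+\rho)\big)=\frac{\rho}{1+\rho}A(\log\rho)+\frac{\rho}{(1+\rho)^2}R\ge\frac{1}{9\rho}\Id .
$$
Thus $A(h)\lesssim A(\Psi)$ for $|\eta|\le1$, where $\Psi=\phi+\log\rho+\log(1+\rho)$. The function $\Psi$ is smooth and psh, and $\Psi-(D+1)\log(1+|\eta|^2)$ is bounded above. By Lemma \ref{envelopeLem}(c) and Corollary \ref{massCor}, the right side of \eqref{contactBound} is $\lesssim|\operatorname{supp}W|$.
\end{proof}

\section{Rich lines are expensive}\label{wellSection}

Fix $x\in E^*$, and let $a=(1,z_0,y_0)\in V$ be a direction that witnesses this. We will show that the fiber above $x$ contributes $\gtrsim d^{k+1}$ to the integral in Lemma \ref{costLem}. We measure the depth of $u$ by
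$$
g(x',\eta)=\phi_0(\eta)+4dK-u(x',\eta).
$$
Since $u\le h$, the first part of \eqref{sigmaChoice} gives
\begin{equation}\label{gPositive}
g(x',\eta)\ge-W(x')\ell(\eta)\ge0\qquad\text{for all $x'$ and all }\eta\in\cK .
\end{equation}

We need two consequences of the inequalities $A(u)\ge0$ and $\nabla_x^2u\le C_1K\Id$.
\begin{itemize}
\item[(P1)] The function $\eta\mapsto u(x,\eta)+C_1K|\eta|^2$ is psh.
\item[(P2)] For $q\in\CC^n$, the function $U(t,\tau)=u(x+t\Re q,\tau q)$ satisfies $\Delta U\ge-C_1K|\Im q|^2$ on $\RR\times\CC$, in the sense of distributions.
\end{itemize}
Both inequalities survive mollification, so it suffices to check these claims for smooth $u$. In that case (P1) is immediate from the definition of $A$, and (P2) follows from the identity
$$
\sum_{i,j}A(u)_{ij}q_i\bar q_j=\Delta U+\nabla_x^2u[\Im q,\Im q].
$$

\subsection{Depth travels along the line}

\begin{lem}\label{lineLem}
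There is a constant $c_2=c_2(n,D)>0$ so that the following holds if $c_1$ is sufficiently small. Let $q\in\CC^n$ have first coordinate $1$, and suppose $|q-a|\le\gamma$. Then
$$
g(x,\tau q)\ge c_2\lambda K\qquad\text{whenever }r/2\le|\tau|\le r .
$$
\end{lem}
\begin{proof}
Choose a compact set $S\subset\{t\in[-L,L]\colon x+ta\in E\}$ with
$$
I:=\int_S\frac{dt}{1+|t|}>\lambda\log L\gtrsim\lambda K .
$$
We work in $\RR^3=\RR\times\CC$, with points $p=(t,\tau)$. Let
$$
\mathcal O=\{p\colon|p|<10L,\ |\tau|>r'\},\qquad\Sigma=S\times\{|\tau|=r\}\subset\mathcal O .
$$
If $p\in\overline{\mathcal O}$, then $\tau q\in\cK$. By \eqref{phiZero}, $\phi_0(\tau q)$ equals $2D\log|\tau|$ plus a constant, so it is harmonic in $\mathcal O$. Since $|\Im q|\le\gamma$, property (P2) shows that
$$
H(p)=g(x+t\Re q,\tau q)+C_1K\gamma^2(100L^2-|p|^2)
$$
is superharmonic in $\mathcal O$. By \eqref{gPositive}, $H\ge0$. If $t\in S$, then $x+t\Re q$ lies within distance $\gamma L<1$ of $E$, so $W=1$ there. By \eqref{wellBounds} and \eqref{gPositive}, it follows that $H\ge K$ on $\Sigma$.

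We compare $H$ with the single-layer potential
$$
P(p)=\int_S\frac1{2\pi}\int_0^{2\pi}\frac{d\vartheta\,dt'}{|p-(t',re^{i\vartheta})|}.
$$
It is continuous on $\RR^3$ and harmonic off $\Sigma$. It has three further properties.
\begin{itemize}
\item Integrating first in $t'$ gives $P(t,\tau)\lesssim\int_0^{2\pi}\log\big(2+L/|\tau-re^{i\vartheta}|\big)d\vartheta\lesssim\log(L/r)\lesssim K$. Fix $c\gtrsim1$ so that $cP\le K$ everywhere.
\item If $|p|=10L$, then $P(p)\le|S|/(8L)\le I/4$.
\item If $|\tau|\le r$, then $P(0,\tau)\ge I$.
\end{itemize}
Consider the function
$$
c\big(P(p)-I/4\big)-K\,\frac{\log(10L/|\tau|)}{\log(10L/r')} .
$$
It is harmonic in $\mathcal O\setminus\Sigma$, at most $0$ on $\partial\mathcal O$, and at most $K$ on $\Sigma$. By the maximum principle it is at most $H$.

Evaluate this inequality at $(0,\tau)$, where $r/2\le|\tau|\le r$. We have $\log(10L/|\tau|)\lesssim K$, $\log(10L/r')\ge K/d$, and $\gamma^2L^2\le d$. Therefore
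$$
g(x,\tau q)\ge\tfrac34cI-O(dK).
$$
Since $I\gtrsim\lambda K$ and $d=c_1\lambda$, the lemma follows.
\end{proof}

\subsection{Depth spreads across the variety}
Lemma \ref{lineLem} concerns only a tiny ball of directions. We now enlarge this ball to unit size, at the cost of a constant factor in the depth.

\begin{lem}\label{spreadLem}
The following holds if $c_1$ is sufficiently small. Let $(\tau,z,b)\in\CC\times\CC^k\times\CC^m$ satisfy
\begin{equation}\label{box}
r/2\le|\tau|\le r,\qquad|z-z_0|\le1,\qquad|b|\le s .
\end{equation}
Then there is a solution $y\in\CC^m$ of $G(z,y)=b$ for which $\eta=\tau(1,z,y)$ lies in $\cK$ and satisfies $u(x,\eta)<w(\eta)$.
\end{lem}
\begin{proof}
Fix $\tau$ and $b$, and let $z$ vary in the ball $|z-z_0|\le1/s$. Let $\mathcal Y(z)$ be the list of points $\eta=\tau(1,z,y)$, where each $y_j$ runs through the roots of $G_j(z,\cdot)-b_j$, counted with multiplicity. The length of this list is independent of $z$, and lies between $1$ and $D^n$.

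These polynomials are monic with coefficients $O(s^{-D})$, so their roots are $O(s^{-D})$. Hence each $\eta\in\mathcal Y(z)$ satisfies $|\eta|\lesssim rs^{-D}=s$. In particular $\eta\in\cK$ and $C_1|\eta|^2\le d$. Define
$$
H(z)=\sum_{\eta\in\mathcal Y(z)}\big(g(x,\eta)+dK-C_1K|\eta|^2\big).
$$
Each summand lies between $g(x,\eta)\ge0$ and $g(x,\eta)+dK$.

We claim that $-H$ is psh. By \eqref{phiZero}, the value of $\phi_0$ on $\mathcal Y(z)$ depends only on $\tau$ and $b$. Away from a proper algebraic subset of $\CC^k$, the roots are locally holomorphic in $z$, and there the claim follows from (P1). The function $H$ is continuous, and a proper algebraic subset is removable for continuous psh functions. This proves the claim.

Suppose that $|z-z_0|\le s$. Then $|G(z,y_0)-b|\lesssim s$. Since each $G_j$ is monic of degree at most $D$, there is a solution of $G(z,y)=b$ with $|y-y_0|\lesssim s^{1/D}=\gamma^2$. Lemma \ref{lineLem} applies to $q=(1,z,y)$, and so $H(z)\ge c_2\lambda K$.

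Now restrict $H$ to a complex line through $z_0$. It is superharmonic and nonnegative on the disk of radius $1/s$, and at least $c_2\lambda K$ on the disk of radius $s$. On the annulus between them, the maximum principle gives
$$
H(z)\ge c_2\lambda K\,\frac{K-\log|z-z_0|}{2K}.
$$
Thus $H(z)\ge c_2\lambda K/2$ for $|z-z_0|\le1$. (If $k=0$, this step is unnecessary.)

For each such $z$, some $\eta\in\mathcal Y(z)$ therefore satisfies
$$
g(x,\eta)\ge\frac{c_2\lambda K}{2D^n}-dK>(D+5)dK,
$$
provided $c_1$ is small. For this $\eta$,
$$
u(x,\eta)<\phi_0(\eta)-(D+1)dK=\phi_0(\eta)+d\log r\le w(\eta).\qedhere
$$
\end{proof}

\subsection{Counting the mass}
\begin{proof}[Proof of Proposition \ref{mainProp}]
Fix $c_1$ so that Lemma \ref{spreadLem} holds. Define the holomorphic map $\Phi(\eta)=(\tau,\zeta,b(\eta))$ on $\{\tau\ne0\}$. Then $w_0=2D\log|\tau|+\tilde w\circ\Phi$, where
$$
\tilde w(\tau,\zeta,b)=\tfrac d2\log(r^2+|\tau|^2+|\zeta|^2)+\log(s^2+|b|^2).
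$$
Since $\log|\tau|$ is pluriharmonic,
$$
\det A(w_0)=|\det\Phi'|^2\,\big(\det A(\tilde w)\big)\circ\Phi .
$$

Let $\mathcal B$ be the set of points $(\tau,\tau z,b)$ with $(\tau,z,b)$ as in \eqref{box}. It has volume $\sim r^{2k+2}s^{2m}$. The matrix $A(\tilde w)$ is block diagonal. On $\mathcal B$, its first block is $\gtrsim dr^{-2}\Id$ and its second is $\gtrsim s^{-2}\Id$. Only the first block, which has size $k+1$, carries the factor $d$. Hence
$$
\int_{\mathcal B}\det A(\tilde w)\gtrsim d^{k+1}.
$$

Let $U_x=\{\eta\in\cK\colon u(x,\eta)<w(\eta)\}$. Lemma \ref{spreadLem} says that $\Phi(U_x)\supset\mathcal B$. By the area formula and \eqref{sigmaChoice},
$$
\int_{U_x}\det A(w)\ge\int_{\mathcal B}\det A(\tilde w)-\gamma d^{k+1}\gtrsim d^{k+1}.
$$
This holds for every $x\in E^*$. Lemma \ref{costLem} now gives $d^{k+1}|E^*|\lesssim|N_1(E)|$.
\end{proof}

\section{Proofs of the main results}

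We first pass from sets to functions. Let $V$ be in normal form with complexity $D$. We claim that for $p>k+1$,
\begin{equation}\label{normalStrong}
\Big\|\sup_{a\in V}\int_{-1}^1f_\delta(x+ta)\frac{dt}{\delta+|t|}\Big\|_p\le C(n,D,p)\log(1/\delta)\|f\|_p .
\end{equation}
Indeed, $f_\delta$ is dominated by a function that is constant on the cubes of the $\delta$-grid and has norm $\lesssim\|f\|_p$. If $E$ is a union of such cubes, then $|N_\delta(E)|\lesssim|E|$. So for functions constant on these cubes, Proposition \ref{mainProp} with $L=1/\delta$ is a restricted weak type estimate at the exponent $k+1$. Marcinkiewicz interpolation with the trivial $L^\infty$ bound gives \eqref{normalStrong}.

\begin{proof}[Proof of Theorem \ref{mainThm}]
After dividing $\Omega$ into $n$ pieces and permuting coordinates, we may assume that $|e_1|\ge n^{-1/2}$ for all $e\in\Omega$. The slopes $(e_2,\ldots,e_n)/e_1$ form a bounded semi-algebraic set, whose Zariski closure has dimension at most $k$. By Noether normalization over the infinite field $\RR$, there are linear coordinates $(z,y)\in\RR^k\times\RR^m$ in which each $y_j$ satisfies a monic equation over $\RR[z]$ on this closure. In these coordinates the vectors $e/e_1$ lie in a set in normal form.

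The change of coordinates distorts distances and volumes by bounded factors. The substitution $t'=e_1t$ changes the kernel by a bounded factor. Thus \eqref{weakType} follows from Proposition \ref{mainProp}, and \eqref{strongType} follows from it by the interpolation above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{manifoldThm}]
We may assume that $\delta$ is small. Cover $\Omega$ by finitely many pieces. In suitable orthogonal coordinates, each piece consists of the directions of the vectors $(1,z,\Gamma(z))$, where $z$ ranges over a closed cube in $\RR^k$ and $\Gamma$ is smooth. Divide this cube into $O(\delta^{-k\eps})$ cubes of side at most $\delta^\eps$. On each of them, $\Gamma$ is within $O(\delta)$ of a Taylor polynomial $\Gamma_0$ of degree $\lceil1/\eps\rceil$. The equations $y-\Gamma_0(z)=0$ define a set $V$ in normal form, whose complexity depends only on $\Omega$ and $\eps$.

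A tube through $x$ with one of the corresponding directions lies within $O(\delta)$ of $\{x+ta\colon|t|\le1\}$ for some $a\in V$. The average of $|f|$ over it is thus $\lesssim\int_{-1}^1f_{C\delta}(x+ta)\,dt$. By \eqref{normalStrong},
$$
\|\Nik_{\Omega,\delta}f\|_p\le C\delta^{-k\eps}\log(1/\delta)\|f\|_p,\qquad p>k+1 .
$$
Since $\eps$ is arbitrary, this proves the theorem for $p>k+1$.

The set $\Omega$ is covered by $O(\delta^{-k})$ caps of radius $\delta$, and the operator associated to a single cap is bounded on $L^1$. So $\|\Nik_{\Omega,\delta}f\|_1\lesssim\delta^{-k}\|f\|_1$. Interpolating between this and an exponent slightly larger than $k+1$ gives the remaining range.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dimCor}]
Fix $0<\alpha'<\alpha$ and $\beta>\dim E$. By countable stability and a dilation, we may assume that each $x\in E'$ is the midpoint of a unit segment, with direction in $\Omega$, that meets $E$ in a set of dimension greater than $\alpha'$. Choose families $\mathcal Q_j$ of $O(2^{j\beta})$ dyadic cubes of side $2^{-j}$, so that each point of $E$ is covered by $\mathcal Q_j$ for infinitely many $j$. Let $E'_j$ be the set of $x\in E'$ whose segment meets at least $2^{j\alpha'}$ cubes from $\mathcal Q_j$. Each $x\in E'$ lies in infinitely many of the sets $E'_j$, since otherwise its segment would meet $E$ in a set of dimension at most $\alpha'$.

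Let $\delta=2^{-j}$, and let $f$ be the indicator function of $N_\delta(\bigcup\mathcal Q_j)$. Then $\Nik_{\Omega,\delta}f\gtrsim\delta^{1-\alpha'}$ on $N_\delta(E_j')$. By Theorem \ref{manifoldThm} with $p=k+1$, the set $E_j'$ is covered by $O(\delta^{-\beta-(k+1)(1-\alpha')-\eps})$ balls of radius $\delta$. Hence $\dim E'\le\beta+(k+1)(1-\alpha')$. Now let $\beta\to\dim E$ and $\alpha'\to\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ergodicThm}]
We may assume that $\Omega'$ is finite and $f\ge0$. Write $x\cdot\omega$ for the action, and let $f_\delta(\omega)$ be the average of $f(x\cdot\omega)$ over $|x|\le\delta$. For $R\ge2\delta$, define
$$
M_{e,R}(\omega)=\frac1{\log(R/\delta)}\int_{-R}^Rf_\delta(te\cdot\omega)\frac{dt}{\delta+|t|}.
$$
We use Calder\'on's transference argument. Dilate \eqref{strongType} by the factor $R$, and apply it to the function $x\mapsto f(x\cdot\omega)\chi_{B(0,R'+2R)}(x)$. Integrate the $p$-th power in $\omega$, divide by $|B(0,R')|$, and let $R'\to\infty$. The result is
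$$
\Big\|\max_{e\in\Omega'}M_{e,R}\Big\|_p\le C_p\|f\|_p .
$$
The function $M_{e,R}$ is a positive combination of averages of $f_\delta$ over intervals $[-t,t]e$. As $R\to\infty$, the total weight tends to $2$, while the weight of any bounded range of $t$ tends to $0$. By the mean ergodic theorem, $M_{e,R}\to2\mathbb E_ef_\delta$ in $L^p$. Finally, $f_\delta\to f$ in $L^p$ as $\delta\to0$.
\end{proof}

\end{document}
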